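\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\vv}{\mathrm v}
\newcommand{\ww}{\mathrm w}
\newcommand{\PP}{\mathrm P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\Dv}{\Delta_{\phi,\mathrm v}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The weighted pseudo-Calabi flow]{Long time existence and convergence of the weighted pseudo-Calabi flow}
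\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pseudo-Calabi flow extends the normalized K\"ahler--Ricci flow to an arbitrary K\"ahler class, and its fixed points are the constant scalar curvature K\"ahler (cscK) metrics. We prove that on every compact K\"ahler manifold it exists for all time from every initial metric, and that it converges exponentially fast whenever the class contains a cscK metric. We prove the corresponding results for the $(\vv,\ww)$-cscK equation of Lahdili with arbitrary weights $\vv>0$ and $\ww$, and in particular for Simanca's extremal flow.

The main tool is a H\"older estimate for the linearized complex Monge--Amp\`ere operator on a compact K\"ahler manifold, which assumes only two-sided bounds for the volume form. It is a complex counterpart of a theorem of Caffarelli and Guti\'errez.
\end{abstract}
\maketitle

\section{Introduction}

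In this paper we show that K\"ahler metrics of constant weighted scalar curvature can be found by running a parabolic flow from an arbitrary initial metric. Let $X$ be a compact connected K\"ahler manifold of dimension $n$ and $\alpha$ a K\"ahler class. Let $\T\subset{\rm Aut}_{\rm red}(X)$ be a real torus, possibly trivial, with momentum polytope $\PP$, and let $\vv>0$ and $\ww$ be smooth functions on $\PP$. Lahdili \cite{Lah} associates a weighted scalar curvature to each $\T$-invariant K\"ahler metric $\omega\in\alpha$ with momentum map $m_\omega:X\to\PP$, and calls $\omega$ a \emph{$(\vv,\ww)$-cscK metric} if
\begin{equation}\label{main}
\Scal_\vv(\omega)=\ww(m_\omega).
\end{equation}
The integrals of the two sides against $\omega^n$ do not depend on $\omega$. We assume throughout that they are equal, which is necessary for \eqref{main}. The \emph{$(\vv,\ww)$-pseudo-Calabi flow} is
\begin{equation}\label{flow}
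\frac{\partial\omega_t}{\partial t}=dd^cf_t,\qquad
\Delta_{\omega_t,\vv}f_t=\frac{\ww(m_{\omega_t})-\Scal_\vv(\omega_t)}{\vv(m_{\omega_t})},
\end{equation}
where $\Delta_{\omega,\vv}$ is the Laplacian of $\omega$ relative to the measure $\vv(m_\omega)\omega^n$. It contains the following cases.
\begin{enumerate}
\item If $\T$ is trivial, \eqref{flow} reads $\partial_t\omega=-\Ric(\omega)+H_\omega\Ric(\omega)$, with $H_\omega$ the harmonic projection. This flow appears in the work of Guan \cite{Gu}, Simanca \cite{Si} and Rubinstein \cite{Ru}, and was named the pseudo-Calabi flow by Chen--Zheng \cite{CZ}. When $c_1(X)$ is a multiple of $\alpha$, it is the normalized K\"ahler--Ricci flow.
\item If $\T$ is maximal, $\vv=1$ and $\ww$ is the extremal affine function, it is Simanca's flow \cite{Si} towards Calabi's extremal metrics.
\item For the other weights listed in \cite[Section 3]{Lah}, the fixed points describe K\"ahler--Ricci solitons, conformally K\"ahler Einstein--Maxwell metrics, and extremal Sasaki metrics.
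\end{enumerate}

For the K\"ahler--Ricci flow, long time existence is due to Cao \cite{Cao}, and convergence to a K\"ahler--Einstein metric, when there is one, to Cao, Perelman and Tian--Zhu \cite{TZhu}. In a general class, Chen--Zheng \cite{CZ} proved that the flow (i) exists for a short time, that it continues while the Ricci curvature is bounded, and that it converges if it starts close to a cscK metric. K.~Zhang \cite{Zh} settled the corresponding questions for Rubinstein's discretization, and the toric case of the flow is studied in \cite{TZ}. To our knowledge, long time existence has remained open in general. For the fourth order Calabi flow it fails, even on a projective space \cite{OA}. Our first result is the following.

\begin{thm}\label{thm:exist}
For every $\T$-invariant K\"ahler metric $\omega_0\in\alpha$, the flow \eqref{flow} has a unique smooth solution starting at $\omega_0$ and defined for all $t\ge0$.
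\end{thm}

Let $\G$ be the identity component of the centralizer of $\T$ in ${\rm Aut}(X)$, and let $\cJ=I-J$ be Aubin's functional. The weighted Mabuchi energy $\cM=\cM_{\vv,\ww}$ of \cite{Lah} is \emph{coercive} if there are $\delta,C>0$ such that $\cM(\omega)\ge\delta\inf_{g\in\G}\cJ(g^*\omega)-C$ for all $\T$-invariant K\"ahler metrics $\omega\in\alpha$.

\begin{thm}\label{thm:conv}
If $\cM_{\vv,\ww}$ is coercive, then every solution of \eqref{flow} converges exponentially fast, in the $C^\infty$ topology, to a $(\vv,\ww)$-cscK metric.
\end{thm}

The existence of a solution of \eqref{main} implies coercivity. This is due to Berman--Darvas--Lu \cite{BDL} when $\T$ is trivial, and to Apostolov--Jubert--Lahdili \cite{AJL} when $\T$ is maximal. We thus obtain

\begin{cor}\label{cor:main}
Let $\T$ be trivial or maximal. Then $\alpha$ contains a $(\vv,\ww)$-cscK metric if and only if one, and then every, solution of \eqref{flow} converges smoothly. In particular, if $\alpha$ contains a cscK metric, the pseudo-Calabi flow converges to a cscK metric from every K\"ahler metric in $\alpha$.
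\end{cor}

The difficulty in \eqref{flow} is a nonlocal term. It solves a linear elliptic equation for the evolving metric, and we have no control on its time derivative. The following estimate, which is independent of the flow, makes such control unnecessary. We fix a $\T$-invariant reference metric $\omega\in\alpha$ and write $\omega_\phi=\omega+dd^c\phi$ and $\Dv=\Delta_{\omega_\phi,\vv}$.

\begin{thm}\label{thm:holder}
Given $\Lambda>0$, there are $\beta,N,C>0$, depending only on $(X,\omega,\T,\vv)$ and $\Lambda$, with the following property. Let $\omega_\phi$ be a $\T$-invariant K\"ahler metric with $|\log(\omega_\phi^n/\omega^n)|\le\Lambda$, and let $u$ be a smooth $\T$-invariant function with $|\Dv u|\le\tr_{\omega_\phi}\omega$. Then
\begin{equation}\label{holder}
|u(x)-u(y)|\le C\,d_\omega(x,y)^\beta\qquad(x,y\in X),
\end{equation}
and for all $\eps\in(0,1)$ and $U\in C^\infty(X)$,
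\begin{equation}\label{hardy}
\int_X\big(|\nabla u|_\phi^2+\tr_{\omega_\phi}\omega\big)U^2\omega_\phi^n\le\eps\int_X|\nabla U|_\phi^2\,\omega_\phi^n+C\eps^{-N}\int_XU^2\omega_\phi^n .
\end{equation}
\end{thm}

We add some comments on these results and on the origin of the methods.

\smallskip
For trivial $\T$, Theorem \ref{thm:holder} concerns the linearized complex Monge--Amp\`ere operator, with no bound on the eigenvalues of $\omega_\phi$. The real analogue is the theorem of Caffarelli--Guti\'errez \cite{CG}, which rests on the affine geometry of the sections of a convex function. In the complex case, an interior estimate was obtained by Y.~Xu \cite{Xu} when the determinant is close to a constant and the potential is close to a smooth one. Our theorem has no smallness assumption, but it uses the compactness of $X$.

\smallskip
As a substitute for the sections at scale $r$, we take the balls of an auxiliary metric which depends on $r$ and has a lower Ricci bound. This metric solves an equation used by Berman \cite{Be} and Darvas--Zhang \cite{DZ} to regularize potentials. It may be collapsed, and we have no bound on its bisectional curvature. In place of Hessian comparison we prove that, under a lower Ricci bound alone, Lipschitz functions are within a bounded distance of quasi-plurisubharmonic ones (Proposition \ref{prop:psh}). The use of auxiliary Monge--Amp\`ere equations as barriers comes from Chen--Cheng \cite{CC}, Guo--Phong--Song--Sturm \cite{GPSS} and Guedj--T\^o \cite{GT}, and the integral approach to the Laplacian estimate from Chen--He \cite{CH} and \cite{CC}.

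\smallskip
It is known that coercivity implies the existence of a solution of \eqref{main}. This was proved by Chen--Cheng \cite{CC} in the cscK case, by Di Nezza--Jubert--Lahdili \cite{DJL} and Han--Liu \cite{HL} for log-concave $\vv$, and by Jubert--Pan \cite{JP} in general; see \cite{Tr,JP} for the relation with uniform K-stability. We do not use these theorems, and Theorem \ref{thm:conv} gives a parabolic proof of them. We do not describe the behaviour of the flow as $t\to\infty$ when \eqref{main} has no solution.

\subsection{Outline of the paper}
In Section \ref{sec:flow} we write \eqref{flow} in terms of potentials and bound the entropy along it. Section \ref{sec:ricci} constructs quasi-plurisubharmonic functions under a lower Ricci bound. They serve as barriers in Section \ref{sec:harnack}, where we prove a weak Harnack inequality at a single scale. In Section \ref{sec:holder} we compare different scales and prove Theorem \ref{thm:holder}. Section \ref{sec:apriori} bounds all derivatives of a solution of the flow in terms of its entropy, and Section \ref{sec:proofs} deduces Theorems \ref{thm:exist} and \ref{thm:conv}. The standard parabolic theory is collected in Appendix \ref{app}.

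\section{The flow of potentials}\label{sec:flow}

We normalize $dd^c=i\partial\bar\partial$. For a K\"ahler form $\eta$ we put $\eta_\rho=\eta+dd^c\rho$, $\Delta_\eta=\tr_\eta dd^c$ and $\langle\nabla f,\nabla h\rangle_\eta={\rm Re}\,\eta^{j\bar k}f_jh_{\bar k}$. The scalar curvature is $\tr_\eta\Ric(\eta)$, which is half the Riemannian one. A subscript $\phi$ refers to $\omega_\phi$, and ``invariant'' means $\T$-invariant.

We use the following facts freely. For a smooth $g>0$, the equation $\eta_\rho^n=e^\rho g\,\eta^n$ has a unique smooth solution with $\eta_\rho>0$, and so does $\eta_\rho^n=g\,\eta^n$, $\sup\rho=0$, when the masses agree \cite{Au,Ya}. By Ko\l odziej's theorems \cite{Ko}, there is $\beta_0>0$ such that a bound for $\omega_\rho^n/\omega^n$ in $L^2(\omega^n)$ gives a bound for $\rho-\sup\rho$ in $C^{\beta_0}(X,\omega)$.

\subsection{The equations}
Choose a basis of the Lie algebra of $\T$. The momentum map $m_\phi=(m_\phi^i)$ of an invariant metric $\omega_\phi$ is normalized by $m_\phi(X)=\PP$, see \cite[Lemma 1]{Lah}. There are real holomorphic vector fields $Z_i$, independent of $\phi$, such that
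\begin{equation}\label{Z}
Z_iu=\langle\nabla m_\phi^i,\nabla u\rangle_\phi,\qquad m^i_\phi=m^i_0+Z_i\phi,\qquad {\rm Lie}_{Z_i}\omega_\phi=dd^cm_\phi^i .
\end{equation}
Define
\[
\mu=\vv(m_\phi)\,\omega_\phi^n=e^F\omega^n,\qquad \Dv=\Delta_\phi+\sum_i(\log\vv)_{,i}(m_\phi)Z_i .
\]
Then $\int h\,\Dv u\,\mu=-\int\langle\nabla h,\nabla u\rangle_\phi\,\mu$, and the variation of $\mu$ is $(\Dv\dot\phi)\mu$. Momentum maps take values in $\PP$. So there is a constant $C_\vv$, equal to $0$ if $\vv$ is constant, such that
\begin{equation}\label{drift}
\big|(\Dv-\Delta_\phi)(\psi-\phi)\big|\le C_\vv\quad\text{for all invariant $\psi$ with }\omega_\psi\ge0 .
\end{equation}
Computing the divergence of $Z_i$ with respect to $\mu$ gives
\begin{equation}\label{Lm}
\Dv m^i_\phi=Z_iF+\Delta_\omega m_0^i .
\end{equation}
In our normalization, the weighted scalar curvature is
\[
\Scal_\vv(\omega_\phi)=\vv(m_\phi)\Scal(\omega_\phi)-2\Delta_\phi\vv(m_\phi)+\sum_{i,j}\vv_{,ij}(m_\phi)\langle\nabla m^i_\phi,\nabla m^j_\phi\rangle_\phi .
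\]
Together with \eqref{Lm}, this yields
\[
\cS:=\frac{\Scal_\vv(\omega_\phi)-\ww(m_\phi)}{\vv(m_\phi)}=-\Dv F+\tr_\phi\Ric(\omega)-b_0(\cdot,m_\phi),
\]
where $b_0(x,p)=\ww(p)/\vv(p)+\sum_i(\log\vv)_{,i}(p)\Delta_\omega m^i_0(x)$ is a fixed smooth function on $X\times\PP$. Since $\int\cS\,\mu=0$, we can define an invariant function $\Psi=\Psi(\phi)$ by
\begin{equation}\label{Psi}
\Dv\Psi=\tr_\phi\Ric(\omega)-b_0(\cdot,m_\phi),\qquad\int_X(F-\Psi)\,\mu=0 .
\end{equation}
The flow \eqref{flow} becomes
\begin{equation}\label{pot}
\dot\phi=f:=F-\Psi .
\end{equation}
It preserves the weighted energy $\int_0^1\int_X\phi\,\vv(m_{s\phi})\omega_{s\phi}^n\,ds$ of \cite[Lemma 3]{Lah}. We normalize this energy to be zero, so that each $\phi_t$ vanishes somewhere. Along the flow,
\begin{equation}\label{heat}
\begin{split}
(\partial_t-\Dv)F&=b_0(\cdot,m_\phi)-\tr_\phi\Ric(\omega),\\
(\partial_t-\Dv)\phi&=F-\Psi+\tr_\phi\omega+O(1),
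\end{split}
\end{equation}
where $O(1)$ is bounded by $n+C_\vv$.

\subsection{The entropy}
The Mabuchi energy is defined by $d\cM(\dot\phi)=-\int\dot\phi\,\cS\,\mu$ and $\cM(0)=0$. As $\Dv f=-\cS$,
\begin{equation}\label{dissip}
\frac{d}{dt}\cM(\phi_t)=-D(t),\qquad D(t):=\int_X|\nabla f|^2_\phi\,\mu .
\end{equation}
Put $\Ent(\phi)=\int F\mu$, which is bounded from below. By the weighted Chen--Tian formula \cite[Theorem 5]{Lah}, $\cM-\Ent$ is a constant plus a sum of energy terms. If $\sup\phi=0$, each of them is bounded by $C\sum_j\int(-\phi)\,\omega_\phi^j\wedge\omega^{n-j}$. Hence
\begin{equation}\label{CT}
|\cM-\Ent|\le C(1+\cJ).
\end{equation}

\begin{lem}\label{lem:ent}
Along a solution of \eqref{pot}, $\Ent(\phi_t)$ is bounded for $0\le t\le t_1$ in terms of $t_1$ and of upper bounds for $\cM(\phi_0)$ and $\cJ(\phi_0)$.
\end{lem}

\begin{proof}
Recall that $d\cJ(\dot\phi)=\int\langle\nabla\phi,\nabla\dot\phi\rangle_\phi\,\omega_\phi^n$ and $\int|\nabla\phi|_\phi^2\,\omega_\phi^n\le nI\le n(n+1)\cJ$. So $y=(1+\cJ(\phi_t))^{1/2}$ satisfies $y'\le C\sqrt D$. By \eqref{dissip} and \eqref{CT},
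\[
y(t)\le y(0)+C\sqrt t\,\big(\cM(\phi_0)-\cM(\phi_t)\big)^{1/2}\le y(0)+C\sqrt t\,\big(\cM(\phi_0)_+^{1/2}+y(t)\big).
\]
This bounds $y$ on an interval whose length does not depend on the solution. Since $\cM$ decreases, we can iterate. The entropy bound then follows from \eqref{CT}.
\end{proof}

The next lemma says that, under an entropy bound, oscillations grow sublinearly with $\sup F$.

\begin{lem}\label{lem:osc}
Let $\omega_\phi$ be an invariant K\"ahler metric, $F^0=\log(\omega_\phi^n/\omega^n)$ and $M=1+\sup F^0$. Suppose that $\int|F^0|\,\omega_\phi^n\le E$, and let $u$ be a smooth invariant function with $|\Dv u|\le1+\tr_\phi\omega$. Then
\[
\osc\phi+\osc u\le C(E)\,M^{n/(n+1)} .
\]
\end{lem}

\begin{proof}
Put $\Theta=M^{n/(n+1)}$ and normalize all potentials to have supremum zero. By Tian's estimate \cite{Ti}, $\int e^{-2a_0\phi}\omega^n\le C$ for a fixed $a_0>0$. So the solution of $\omega_\chi^n=ce^{-a_0\phi}\omega^n$, where $c\ge1/C$ is the normalizing constant, satisfies $|\chi|\le C$. At any point where $\omega_\phi\ge\frac12\omega_\chi$ we have
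\begin{equation}\label{pt}
-\phi\le C(1+F^0_+).
\end{equation}
Applying this at a minimum of $\phi-\chi/2$ gives $\osc\phi\le CM$, with no use of $E$.

Next solve $\omega_\rho^n=b^{-1}\sqrt{1+(F^0)^2}\,\omega_\phi^n$, where $1\le b\le C(E)$. The bound just proved gives $\osc\rho\le CM$. For $0<\delta\le\frac12$, at a minimum of $\phi-\delta\rho-\chi/2$ we have $\omega_\phi\ge\delta\omega_\rho+\frac12\omega_\chi$. There $F^0\le b\delta^{-n}$ and \eqref{pt} holds. Therefore $\phi\ge-C(\delta M+\delta^{-n})$ on $X$. Taking $\delta=\frac12M^{-1/(n+1)}$ gives $\osc\phi\le C\Theta$.

To estimate $u$, give $X$ the probability measure proportional to $\omega_\phi^n$. Fix $a\in(0,\frac12]$ with $n\big(\frac{1+a}{2a}\big)^{1/n}>n+C_\vv$, and let $s$ be such that $\{u>s\}$ has measure at most $a$. Choose a smooth function $\chi'$ of $u$ with $\one_{\{u\ge s+1\}}\le\chi'\le\one_{\{u>s\}}$, let $\bar\chi'$ be its mean, and put $g=1+(\chi'-\bar\chi')/(2a)$. Then $\frac12\le g\le C$, the mean of $g$ is $1$, and $g\ge\frac{1+a}{2a}$ on $\{u\ge s+1\}$. By the first part, the solution of $\omega_\psi^n=g\,\omega_\phi^n$ has $\osc\psi\le C\Theta$. By \eqref{drift} and the arithmetic-geometric mean inequality,
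\[
\Dv\big(u-\phi+K(\psi-\phi)\big)\ge-C+K\big(ng^{1/n}-n-C_\vv\big).
\]
For a large fixed $K$ this is positive on $\{u\ge s+1\}$. The maximum principle gives
\begin{equation}\label{quant}
\sup u\le s+C\Theta .
\end{equation}

If $\vv$ is constant we may take $a=\frac12$ and $s$ a median. Applying \eqref{quant} to $\pm u$ then proves the lemma. Use this case, with the trivial torus, for a first eigenfunction of $\Delta_\phi$ of sup norm $1/\lambda_1$. It shows that $1/\lambda_1\le C\Theta$. For general $\vv$, the variance of $u$ is therefore at most
\[
C\Theta\int_X|\nabla u|_\phi^2\,\mu=-C\Theta\int_X(u-\inf u)\,\Dv u\,\mu\le C\Theta\osc u .
\]
By Chebyshev's inequality, we can take $s=\bar u+C(\Theta\osc u)^{1/2}$ in \eqref{quant}. The same applies to $-u$. Thus $\osc u\le C\Theta+C(\Theta\osc u)^{1/2}$, and the claim follows.
\end{proof}

\section{K\"ahler metrics with a lower Ricci bound}\label{sec:ricci}

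Let $\eta$ be a K\"ahler metric on $X$ with $\Ric(\eta)\ge-\eta$. Distances $d$, open balls $B(x,R)$, volumes $|A|$ and averages refer to $\eta$. The operator $G=(1-\Delta_\eta)^{-1}$ is symmetric, preserves positivity, and fixes the constants. The following estimates are standard. Their constants depend only on $n$ and on the radii involved.
\begin{itemize}
\item[(a)] $|B(x,R)|\le C|B(y,r)|$ whenever $d(x,y)\le R$.
\item[(b)] There is $\kappa=\kappa(n)>1$ such that, for $B=B(x,R)$ and $\bar f=\fint_Bf$,
\[
\fint_B|f-\bar f|\le C\fint_B|\nabla f|,\qquad
\Big(\fint_B|f|^{2\kappa}\Big)^{\frac1{2\kappa}}\le C\Big(\fint_B|\nabla f|^2\Big)^{\frac12}+C\fint_B|f| .
\]
\item[(c)] $G\,d(x,\cdot)\le d(x,\cdot)+C$.
\item[(d)] $Gf(x)\ge c\fint_{B(x,R)}f$ for $f\ge0$, with $c>0$.
\item[(e)] $|\nabla Gf|\le C\sup|f|$, and $|G(\dv V)|\le C\sup|V|$ for vector fields $V$.
\end{itemize}
Here (a) is volume comparison, (b) is in \cite{Bu,MS}, and (c) is Laplacian comparison for $(1+d(x,\cdot)^2)^{1/2}$. Estimates (d) and (e) follow by integrating in time the heat kernel lower bound and the gradient estimates of Li--Yau \cite{LY}. For the last one, multiply the Li--Yau inequality for the heat kernel $p_t(x,\cdot)$ by $p_t$ and integrate over $X$. This gives $\int|\nabla p_t|\le Ct^{-1/2}$ for $t\le1$, and larger times are handled by the semigroup property.

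\begin{lem}\label{lem:bump}
Suppose that $\Ric(\eta)\ge-\frac12\eta$. There are $a,L>0$, depending only on $n$, such that for each $x\in X$ there is a smooth function $b_x\le1$ with $\eta+dd^cb_x>0$, $b_x(x)\ge2a$, and $b_x\le0$ outside $B(x,L)$.
\end{lem}

\begin{proof}
We first find a function which is large near $x$ on average. Let $\chi$ be smooth with $\one_{B(x,1)}\le\chi\le\one_{B(x,2)}$, and solve $\eta_\zeta^n=e^{\zeta-\chi}\eta^n$. The maximum principle gives $0\le\zeta\le1$. Also $\Delta_\eta\zeta\ge n(e^{(\zeta-\chi)/n}-1)\ge\zeta-\chi$, so $\zeta\le G\chi$. Equality of the total masses gives
\[
2\int_X\zeta\ge\int_Xe^{-\chi}(e^\zeta-1)=\int_X(1-e^{-\chi})\ge\tfrac12|B(x,1)| .
\]
By (c) and the symmetry of $G$, for $R>2$,
\[
\int_{X\setminus B(x,R)}\zeta\le\int_X\chi\,G\one_{X\setminus B(x,R)}\le\frac{C|B(x,2)|}{R-2}.
\]
So $\int_{B(x,R)}\zeta\ge\frac18|B(x,1)|$ for some $R=R(n)$, and (d) gives $G\zeta(x)\ge c_0(n)>0$. If $d(x,y)\ge L>2$, then $\chi\le d(y,\cdot)/(L-2)$, and (c) gives $G\zeta(y)\le G^2\chi(y)\le C/(L-2)$. Fix $L$ so that this is at most $c_0/4$.

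The function $G\zeta$ has the shape we want, but its complex Hessian is not controlled. For $0\le s\le\frac12$ we therefore solve
\[
\eta_s^n=e^{\rho_s-s\zeta}\eta^n,\qquad\eta_s:=\eta+dd^c\rho_s .
\]
The solution depends smoothly on $s$, and $\rho_0=0$. As $\eta_\zeta>0$,
\[
\Ric(\eta_s)=-\eta_s+\Ric(\eta)+(1-s)\eta+s\eta_\zeta\ge-\eta_s .
\]
So (e) holds for $G_s=(1-\Delta_{\eta_s})^{-1}$. Differentiating the equation twice in $s$, we find
\[
u:=\partial_s\rho_s=G_s\zeta,\qquad\partial^2_s\rho_s=-G_s\big(|dd^cu|^2_{\eta_s}\big).
\]
In the metric $\eta_s$, the functions $u$, $|\nabla u|$ and $\Delta u=u-\zeta$ are bounded by constants depending only on $n$. Bochner's formula gives
\[
|dd^cu|^2\le\Delta|\nabla u|^2-2\dv(\Delta u\,\nabla u)+2(\Delta u)^2+|\nabla u|^2 .
\]
Applying $G_s$, and using $G_s\Delta=G_s-1$ and (e), we get $-C\le\partial_s^2\rho_s\le0$. Hence, at every point,
\[
sG\zeta-Cs^2\le\rho_s\le sG\zeta .
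\]
Fix $s\in(0,\frac12]$ with $Cs\le c_0/4$, and take $a=sc_0/4$ and $b_x=\rho_s-a$.
\end{proof}

\begin{prop}\label{prop:psh}
Suppose that $\Ric(\eta)\ge-\frac12\eta$. For every $1$-Lipschitz function $f$ on $(X,\eta)$ there is a smooth function $\tilde f$ with $|\tilde f-f|\le C(n)$ and $dd^c\tilde f\ge-C(n)\eta$.
\end{prop}

\begin{proof}
Choose a finite set $Y\subset X$ such that the open sets $\{b_y>a\}\subset B(y,L)$, $y\in Y$, cover $X$. With $\lambda=a/(2L+1)$, put
\[
\Phi(z)=\max\{b_y(z)+\lambda f(y):\ y\in Y,\ d(y,z)<L+1\}.
\]
A point $y$ with $b_y(z)>a$ contributes more than $\lambda f(z)+a-\lambda L=\lambda f(z)+\lambda(L+1)$. A point $y$ with $d(y,z)\ge L$ contributes at most this amount, so it does not affect the maximum. It follows that $\Phi$ is locally the maximum of a fixed finite family of smooth $\eta$-plurisubharmonic functions, and that $0\le\Phi-\lambda f\le1+a$. By Richberg's theorem \cite{Ri}, $\Phi$ is a uniform limit of smooth $2\eta$-plurisubharmonic functions. It remains to divide by $\lambda$.
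\end{proof}

Now let $\T$ preserve $\eta$. We write $d_y=d(\cdot,\T\cdot y)$ and $N(y,L)=\{d_y\le L\}$. A compact invariant set $A\subset N(y,L)$ is called \emph{$\delta$-thin} if $|A\cap B(y,3L)|\le\delta|B(y,3L)|$.

\begin{lem}\label{lem:thin}
Given $M,L\ge1$, there is $\delta=\delta(n,M,L)>0$ such that, for every $\delta$-thin set $A\subset N(y,L)$, there is a smooth invariant $\rho$ with $\eta_\rho>0$, $-1\le\rho\le0$, and $\eta_\rho^n\ge M\eta^n$ on $A$.
\end{lem}

\begin{proof}
Let $B=B(y,3L)$. Take an invariant open set $A'$ with $A\subset A'\subset\{d_y<3L/2\}$ and $|A'\cap B|\le2\delta|B|$. Choose a smooth invariant $g$ with $1\le g\le eM$, equal to $eM$ on $A$ and to $1$ outside $A'$. Solve $\eta_\rho^n=e^\rho g\,\eta^n$. The maximum principle gives $\rho\le0$, and shows that a negative minimum of $\rho$ lies in $A'$. It thus suffices to prove that $\rho\ge-1$ on $A'$.

For $s\in[\frac12,1]$ put $f_s=(-\rho-s)_+$. Integration by parts gives
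\[
\int_Xf_s(e^\rho g-1)\eta^n=\sum_{j=0}^{n-1}\int_Xdf_s\wedge d^cf_s\wedge\eta_\rho^j\wedge\eta^{n-1-j}\ge\frac1n\int_X|\nabla f_s|^2\eta^n .
\]
On $\{f_s>0\}\setminus A'$ we have $e^\rho g-1\le-\frac13$. Hence $\int_X(|\nabla f_s|^2+f_s)\le CM\int_{A'}f_s$. The translates of $B$ centred at a maximal $L$-separated subset of $\T\cdot y$ cover $A'$, and by (a) they have bounded overlap. By invariance,
\[
\int_B\big(|\nabla f_s|^2+f_s\big)\le CM\int_{A'\cap B}f_s .
\]
Put $Q_s=(\fint_Bf_s^{2\kappa})^{1/2\kappa}$, $a(s)=|A'\cap B\cap\{f_s>0\}|/|B|\le2\delta$ and $q=1-\frac1{2\kappa}$. By (b) and H\"older's inequality,
\[
Q_s\le C\big(MQ_sa(s)^q\big)^{1/2}+CMQ_sa(s)^q .
\]
For small $\delta$ this gives $Q_s\le CMa(s)^q$, and so
\[
a(s')\le\Big(\frac{CM}{s'-s}\Big)^{2\kappa}a(s)^{2\kappa-1}\qquad(\tfrac12\le s<s'\le1).
\]
Since $2\kappa-1>1$, De Giorgi's iteration gives $a(1)=0$ when $\delta$ is small. Thus $\rho\ge-1$ on $A'\cap B$, and by invariance on $A'$.
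\end{proof}

\section{A weak Harnack inequality}\label{sec:harnack}

\begin{defn}\label{def:pair}
A \emph{$\Lambda$-pair} consists of invariant K\"ahler metrics $\eta$ and $\sigma=\eta+dd^c\gamma$, together with a smooth invariant weight $\varpi>0$, such that
\begin{enumerate}
\item $\Ric(\eta)\ge-\frac12\eta$;
\item $|\gamma|+|\log(\sigma^n/\eta^n)|+|\log\varpi|\le\Lambda$;
\item $|\langle\nabla\log\varpi,\nabla(\rho-\gamma)\rangle_\sigma|\le\Lambda$ for all smooth invariant $\rho$ with $\eta_\rho\ge0$.
\end{enumerate}
Replacing $\T$ by the trivial group and $\varpi$ by $1$ gives the associated \emph{unweighted pair}.
\end{defn}

We fix a $\Lambda$-pair. Balls, volumes and averages still refer to $\eta$, and constants may now also depend on $\Lambda$. The operator $\cL=\Delta_\sigma+\langle\nabla\log\varpi,\nabla\,\cdot\,\rangle_\sigma$ is symmetric with respect to $\varpi\sigma^n$, and
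\begin{equation}\label{key}
\cL(\rho-\gamma)\ge\tr_\sigma\eta_\rho-n-\Lambda\quad\text{for all invariant $\rho$ with }\eta_\rho\ge0 .
\end{equation}

\begin{lem}\label{lem:barrier}
\begin{enumerate}
\item For every $y$ there is a smooth invariant $b$ with $d_y\le b\le d_y+C$ and $\cL b\le C$.
\item For $\eps\in(0,1)$ there are $L(\eps)\ge1$ and $\delta(\eps)>0$ such that, for every $\delta(\eps)$-thin set $A\subset N(y,L(\eps))$, there is a smooth function $q\ge0$ with
\[
q(y)\le\eps,\qquad q\ge1\text{ on }\{d_y\ge L(\eps)\},\qquad\cL q\le\eps\text{ on }X,\qquad\cL q\le-1\text{ on }A .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply Proposition \ref{prop:psh} to $-d_y$ and average over $\T$. We obtain an invariant $\rho$ with $\eta_\rho\ge0$ and $|C\rho+d_y|\le C$. By \eqref{key}, we can take $b=C(\gamma-\rho)+C'$.

(ii) Let $q=L^{-1}(b+\gamma-\rho+\Lambda)$, with $\rho$ now given by Lemma \ref{lem:thin}. Then $q\ge d_y/L$, $q(y)\le C/L$ and $\cL q\le C/L$, where $C$ does not depend on $M$ or $L$. On $A$, \eqref{key} gives $\cL q\le L^{-1}\big(C-n(Me^{-\Lambda})^{1/n}\big)$. Choose first $L$, then $M$, then $\delta$.
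\end{proof}

\begin{lem}\label{lem:poincare}
For $B=B(x,R)$ we have $\fint_B(\tr_\sigma\eta+\tr_\eta\sigma)\le C(R)$. Moreover, for Lipschitz $f$,
\begin{equation}\label{poinc}
\fint_B|f-\bar f|\le C(R)\Big(\fint_B|\nabla f|_\sigma^2\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
We show by induction on $j$ that $\int_{B(x,R)}\sigma^j\wedge\eta^{n-j}\le C(R)|B(x,R)|$ for all $R$. Let $\Xi=\sigma^{j-1}\wedge\eta^{n-j}$. Let $\chi$ be a Lipschitz cutoff, equal to $1$ on $B$ and to $0$ outside $B(x,R+1)$, with $d\chi\wedge d^c\chi\le\eta$. Multiply the identity $dd^ce^\gamma=e^\gamma(\sigma-\eta+d\gamma\wedge d^c\gamma)$ by $\chi^2\Xi$ and integrate by parts. The Cauchy--Schwarz inequality gives
\[
\int_X\chi^2e^\gamma\sigma\wedge\Xi\le\int_Xe^\gamma(\chi^2\eta+d\chi\wedge d^c\chi)\wedge\Xi ,
\]
which is the inductive step. The cases $j=1$ and $j=n-1$ give the first claim. The second follows from the $L^1$ inequality in (b), since $|\nabla f|_\eta\le(\tr_\eta\sigma)^{1/2}|\nabla f|_\sigma$.
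\end{proof}

The next proof adapts Moser's logarithmic argument. We put $L_0=L(\frac12)$.

\begin{prop}\label{prop:harnack}
Given $R\ge1$ and $\delta>0$, there is $c>0$ with the following property. Let $h\ge0$ be a smooth invariant function on $\T\cdot B(x,R+3L_0+2)$ with $\cL h\le h$. If $|\{h\ge1\}\cap B(x,R)|\ge\delta|B(x,R)|$, then $h\ge c$ on $B(x,R)$.
\end{prop}

\begin{proof}
For $K\ge2$, the function $\ell=-\log(h+e^{-K})$ satisfies $\ell\le K$ and $\cL\ell\ge|\nabla\ell|^2_\sigma-1$. Let $B'=B(x,R+3L_0+1)$. Let $\chi$ be a $2$-Lipschitz cutoff, equal to $1$ on $B'$ and compactly supported in $B(x,R+3L_0+2)$. Testing against $\chi^2$ and using Lemma \ref{lem:poincare}, we get
\[
\int_X\chi^2|\nabla\ell|_\sigma^2\,\varpi\sigma^n\le\int_X\big(2\chi^2+4|\nabla\chi|^2_\sigma\big)\varpi\sigma^n\le C|B'| .
\]
Since $\ell\le0$ on a definite fraction of $B'$, \eqref{poinc} gives $\fint_{B'}\ell_+\le C$, with $C$ independent of $K$. By (a), we can therefore fix $K$ so large that $A=\{\ell\ge K/4\}\cap N(y,L_0)$ is $\delta(\frac12)$-thin for every $y\in B(x,R)$.

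Let $q$ be the barrier of Lemma \ref{lem:barrier}(ii) for $\eps=\frac12$, and let $z$ be a maximum point of $\ell-Kq$ on $N(y,L_0)$. If $d_y(z)=L_0$, the maximum is at most $0$. Otherwise $z\notin A$, because $\cL(\ell-Kq)\ge K-1>0$ on $A$, and the maximum is less than $K/4$. In both cases $\ell(y)\le3K/4$. That is, $h(y)\ge e^{-3K/4}-e^{-K}$.
\end{proof}

For $0<s\le1$, let $\nu_{y,s}$ be the probability measure defined by $\int f\,d\nu_{y,s}=\big((1-s\Delta_\sigma)^{-1}f\big)(y)$, and put $\nu_y=\nu_{y,1}$.

\begin{cor}\label{cor:kernel}
For an unweighted pair the following hold, with $L_1=L(\frac18)$ and $\delta_1=\delta(\frac18)$.
\begin{enumerate}
\item $\int d(y,\cdot)\,d\nu_{y,s}\le C_1$ for all $s\in(0,1]$.
\item $\nu_y(B(y,L_1)\setminus A)\ge\frac34$ for every $\delta_1$-thin set $A\subset N(y,L_1)$.
\item $\int E\,d\nu_y\ge c(R)\fint_{B(x,R)}E$ for all $y\in B(x,R)$ and all continuous $E\ge0$.
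\end{enumerate}
\end{cor}

\begin{proof}
In Lemma \ref{lem:barrier}(i) we have $(1-s\Delta_\sigma)^{-1}b\le b+C$, which proves (i). In Lemma \ref{lem:barrier}(ii), the function $(1-\Delta_\sigma)(q+\eps)$ is nonnegative, and is at least $1$ on $A$ and outside $B(y,L(\eps))$. Its $\nu_y$-integral is $q(y)+\eps\le2\eps$, which proves (ii).

For (iii), write $\nu_y=h\sigma^n$. Then $h$ is smooth and positive away from $y$, satisfies $\Delta_\sigma h=h$ there, and tends to $+\infty$ at $y$. Let $V=\int_{B(y,L_1)}\sigma^n$ and $A=\{2Vh\ge1\}\cap N(y,L_1)$. Since $\nu_y(B(y,L_1)\setminus A)\le\frac12$, the set $A$ is not $\delta_1$-thin. Let $\vartheta$ be smooth and concave, with $\vartheta(t)=t$ for $t\le1$ and $\vartheta$ constant for $t\ge2$. The function $\tilde h=\vartheta(2Vh)$ is smooth on $X$ and satisfies $\Delta_\sigma\tilde h\le\tilde h$. By Proposition \ref{prop:harnack}, $2Vh\ge\tilde h\ge c(R)$ on $B(y,2R+3L_1)$. We conclude by (a).
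\end{proof}

\section{The H\"older estimate}\label{sec:holder}

In this section $\phi$ is as in Theorem \ref{thm:holder}, with $\sup\phi=0$, so that $|\phi|\le C$. Constants depend on $(X,\omega,\T,\vv,\Lambda)$ and on the indicated parameters.

\subsection{A family of auxiliary metrics}
Fix $A_0\ge1$ with $\Ric(\omega)\ge-A_0\omega$, and let $r_0=1/(2A_0)$. For $0<r\le r_0$, solve
\[
\omega_{\psi_r}^n=\exp\Big(\frac{\psi_r-\phi}{2r}+A_0\phi\Big)\,\omega^n ,
\]
and put
\[
\eta_r=r^{-1}\omega_{\psi_r},\qquad\sigma_r=r^{-1}\omega_\phi,\qquad\gamma_r=r^{-1}(\phi-\psi_r),\qquad\varpi=\vv(m_\phi).
\]
We write $d_r$ and $B_r(x,R)$ for the distance and the balls of $\eta_r$.

\begin{lem}\label{lem:scales}
These data form a $\Lambda'$-pair, with $\Lambda'$ independent of $r$ and with $\cL=r\Dv$. Moreover,
\begin{equation}\label{compare}
\omega\le C\eta_r,\qquad d_r\le Cr^{-1/2}d_\omega^{\,\beta_0/2}.
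\end{equation}
\end{lem}

\begin{proof}
We have
\[
\Ric(\eta_r)=-\tfrac12\eta_r+\big(\tfrac1{2r}-A_0\big)\omega_\phi+\Ric(\omega)+A_0\omega\ge-\tfrac12\eta_r .
\]
Comparing $\omega_{\psi_r}^n$ with $\omega_\phi^n$ at the extrema of $\psi_r-\phi$ gives $|\gamma_r|\le C$. So $\log(\omega_{\psi_r}^n/\omega^n)$ is bounded. Condition (iii) of Definition \ref{def:pair} is \eqref{drift} for $\psi=\psi_r+r\rho$.

Let $e=\tr_{\eta_r}\omega$. The Chern--Lu inequality gives $\Delta_{\eta_r}\log e\ge-\frac12-C_\omega e$, with $C_\omega$ depending only on the curvature of $\omega$. Also $\Delta_{\eta_r}\psi_r=nr-e$. The maximum principle for $\log e-(C_\omega+1)\psi_r$ gives $e\le C$.

For the last inequality we follow Y.~Li \cite{Li}. The $\psi_r$ are bounded in $C^{\beta_0}$. Integration by parts against a cutoff then gives $\int_{B_\omega(z,\delta)}\tr_\omega\omega_{\psi_r}\,\omega^n\le C\delta^{2n-2+\beta_0}$. The function $f=r^{1/2}d_r(x,\cdot)$ satisfies $|\nabla f|_\omega^2\le\tr_\omega\omega_{\psi_r}$ almost everywhere. By Morrey's growth theorem it is bounded in $C^{\beta_0/2}$.
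\end{proof}

\subsection{Comparison of different scales}
Here we use only the unweighted pairs. Let $\mathcal R_s=(1-s\Delta_\phi)^{-1}$. For $s\le r$, the measure $f\mapsto\mathcal R_sf(y)$ is both the measure $\nu_y$ of the pair at scale $s$ and the measure $\nu_{y,s/r}$ of the pair at scale $r$. This is what links different scales.

\begin{lem}\label{lem:good}
Given $R\ge1$ and $\eps>0$, there is $\theta\in(0,\frac12)$ with the following property. Let $r\le r_0$, and let $\xi=\eta_r$, or else let $r=r_0$ and $\xi=\omega$. For every $x$ there is $s\in[\theta r,r/2]$ such that every function $f$ which is $1$-Lipschitz for $\xi$ satisfies
\[
\fint_{B_s(x,R)}|f-\bar f|\,\eta_s^n\le\eps .
\]
\end{lem}

\begin{proof}
In both cases $0<E:=\tr_\phi\xi\le n/r+\Delta_\phi W$ with $|W|\le C$, where $W=-\gamma_r$ or $W=-\phi$. As $\frac d{ds}\mathcal R_sW=\mathcal R_s^2\Delta_\phi W$, we have
\[
\int_0^r\mathcal R_s^2E(x)\,ds\le n+\mathcal R_rW(x)-W(x)\le C .
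\]
So some $s\in[\theta r,r/2]$ satisfies $s\mathcal R_s^2E(x)\le C/|\log2\theta|$. Note that $sE=\tr_{\sigma_s}\xi$. Two applications of Corollary \ref{cor:kernel}(iii) at scale $s$ give
\[
\fint_{B_s(x,R)}\tr_{\sigma_s}\xi\le\frac{C(R)}{|\log2\theta|}.
\]
Since $|\nabla f|^2_{\sigma_s}\le\tr_{\sigma_s}\xi$, the claim follows from \eqref{poinc} when $\theta$ is small.
\end{proof}

It is essential in the next lemma that $R_1$ does not depend on $R$.

\begin{lem}\label{lem:nest}
There is $R_1\ge1$ such that, for all $R\ge1$ and $\eps>0$, there is $\theta=\theta(R,\eps)>0$ for which the following hold for all $x\in X$ and $r\le r_0$.
\begin{enumerate}
\item $B_s(x,1)\subset B_r(x,R_1)$ for every $s\le r$.
\item $B_s(x,R)\subset B_r(x,R_1)$ for some $s\in[\theta r,r/2]$.
\item $B_s(x,R)\subset B_\omega(x,\eps)$ for some $s\in[\theta r_0,r_0/2]$.
\end{enumerate}
\end{lem}

\begin{proof}
Corollary \ref{cor:kernel}(i) at scale $r$ says that
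\begin{equation}\label{moment}
\mathcal R_s\big(d_r(y,\cdot)\big)(y)\le C_1\qquad(s\le r).
\end{equation}

(i) By \eqref{moment} and Corollary \ref{cor:kernel}(iii) at scale $s$, the average of $d_r(y,\cdot)$ over $B_s(x,1)$ is at most $C$ for every $y\in B_s(x,1)$, including $y=x$. So $d_r(x,y)\le2C$.

(ii) Apply Lemma \ref{lem:good} to $f=d_r(x,\cdot)$ with radius $R+3L_1$. By (a), we can arrange that, for all $y\in B_s(x,R)$, the set $\{|f-\bar f|\ge1\}\cap N(y,L_1)$ is $\delta_1$-thin at scale $s$. By Corollary \ref{cor:kernel}(ii), the measure $\mathcal R_s(\cdot)(y)$ gives mass at least $\frac34$ to $\{|f-\bar f|<1\}$. By \eqref{moment}, it gives mass at least $\frac12$ to $\{d_r(y,\cdot)\le2C_1\}$. These two sets therefore meet, and $|f(y)-\bar f|\le2C_1+1$. This applies also to $y=x$, where $f$ vanishes. Hence $d_r(x,y)\le4C_1+2$.

(iii) Apply Lemma \ref{lem:good} to $f=d_\omega(x,\cdot)$ with radius $R+1$. By \eqref{compare}, $f$ is $C$-Lipschitz for $\eta_s$. If $|f(y)-\bar f|\ge\eps/3$ at some $y\in B_s(x,R)$, then $|f-\bar f|\ge\eps/6$ on a ball about $y$ whose radius depends only on $\eps$ and $C$. By (a), this is impossible when the average of $|f-\bar f|$ is small enough. As $f(x)=0$, we get $f<\eps$ on $B_s(x,R)$.
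\end{proof}

\subsection{Decay of oscillation}
Fix $\eps_0>0$ such that every ball $B_\omega(x,\eps_0)$ lies in a holomorphic chart $z$ centred at $x$, with $|z|\le C$ and $dd^c|z|^2\ge\omega$. Take $R=R_1+3L_0+2$ and $\theta=\theta(R,\eps_0)$. For each $x$, Lemma \ref{lem:nest} gives scales $r_k=r_k(x)$, $k\ge1$, with $\theta r_{k-1}\le r_k\le r_{k-1}/2$, such that the sets $S_k=B_{r_k}(x,R)$ satisfy
\[
S_1\subset B_\omega(x,\eps_0),\qquad S_{k+1}\subset B_{r_k}(x,R_1)\subset S_k .
\]

\begin{lem}\label{lem:decay}
There is $\lambda\in(0,1)$ with the following property. Consider the pair at scale $r_k$, weighted or unweighted. If $u$ is a bounded smooth invariant function on $\T\cdot S_k$ with $|\cL u|\le\eps\tr_{\sigma}\eta$ for some $\eps\ge0$, then
\[
\osc_{S_{k+1}}u\le\lambda\osc_{S_k}u+C\eps .
\]
\end{lem}

\begin{proof}
By \eqref{key} with $\rho=0$, we have $\cL\gamma\le n+\Lambda'-\tr_\sigma\eta$. So the functions
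\[
h_\pm=\pm u-\inf_{S_k}(\pm u)+\eps(\gamma+n+2\Lambda')
\]
are nonnegative and satisfy $\cL h_\pm\le\eps(n+\Lambda')\le h_\pm$. One of them is at least $\frac12\osc_{S_k}u$ on at least half of $B_{r_k}(x,R_1)$. By Proposition \ref{prop:harnack}, that one is at least $\frac c2\osc_{S_k}u$ on the whole of this ball, which contains $S_{k+1}$.
\end{proof}

We can now improve the first inequality of \eqref{compare}. The result plays the role of the strict convexity of solutions of the real Monge--Amp\`ere equation.

\begin{prop}\label{prop:strict}
There is $a>0$ such that $\omega\le Cr^a\eta_r$ for all $r\le r_0$.
\end{prop}

\begin{proof}
Fix $x$. The real and imaginary parts of the coordinates $z^j$ are harmonic for every K\"ahler metric. Lemma \ref{lem:decay}, for the unweighted pairs and with $\eps=0$, gives $|z|\le C\lambda^k$ on $S_k$. Suppose that $r_{k+1}<r\le r_k$ with $k\ge1$. By Lemma \ref{lem:nest}(i), $B_r(x,1)\subset S_k$. The Cheng--Yau gradient estimate \cite{CY} on this ball gives
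\[
\tr_{\eta_r}\omega\,(x)\le\sum_j|\partial z^j|^2_{\eta_r}(x)\le C\lambda^{2k}.
\]
Since $r>\theta^{k+1}r_0$, this is at most $Cr^a$, where $\theta^a=\lambda^2$. If $r>r_1\ge\theta r_0$, the claim follows from \eqref{compare}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:holder}]
By Lemma \ref{lem:osc}, $\osc u\le C$. At scale $r_k$, Proposition \ref{prop:strict} gives $|\cL u|\le\tr_\sigma\omega\le Cr_k^a\tr_\sigma\eta$. As $r_k\le2^{-k}r_0$, Lemma \ref{lem:decay} yields $\osc_{S_k}u\le C\lambda_1^k$ for some $\lambda_1<1$. By \eqref{compare} and $r_k\ge\theta^kr_0$, the set $S_k$ contains $B_\omega(x,c\,\theta^{k/\beta_0})$. This proves \eqref{holder}.

For \eqref{hardy}, we start from the identity
\[
\Delta_\phi e^{-\gamma_r}=e^{-\gamma_r}\big(\tr_\phi\eta_r-n/r+|\nabla\gamma_r|_\phi^2\big).
\]
Multiply it by $U^2\omega_\phi^n$, integrate by parts and use the Cauchy--Schwarz inequality. Since $\gamma_r$ is bounded, Proposition \ref{prop:strict} gives
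\begin{equation}\label{hardy1}
\int_X\tr_\phi\omega\;U^2\omega_\phi^n\le Cr^a\int_X\tr_\phi\eta_r\;U^2\omega_\phi^n\le Cr^a\int_X\big(|\nabla U|_\phi^2+r^{-1}U^2\big)\omega_\phi^n .
\end{equation}
Next, mollify $u$ at a small scale $\delta$ with respect to $\omega$. By \eqref{holder}, we get $\tilde u$ with $|u-\tilde u|\le C\delta^\beta$ and $|\nabla\tilde u|_\omega^2+|dd^c\tilde u|_\omega\le C\delta^{-2}$. The $Z_i$ are fixed vector fields and $\tr_\phi\omega\ge c$. So $u'=u-\tilde u$ satisfies $|\Dv u'|+|\nabla\tilde u|_\phi^2\le C\delta^{-2}\tr_\phi\omega$. From
\[
\int_X|\nabla u'|_\phi^2U^2\mu=-\int_Xu'U^2\Dv u'\,\mu-2\int_Xu'U\langle\nabla u',\nabla U\rangle_\phi\,\mu
\]
we deduce
\[
\int_X|\nabla u|_\phi^2U^2\omega_\phi^n\le C\delta^{2\beta}\int_X|\nabla U|_\phi^2\,\omega_\phi^n+C\delta^{-2}\int_X\tr_\phi\omega\;U^2\omega_\phi^n .
\]
Insert \eqref{hardy1}, and choose $\delta^{2\beta}$ and $r^a\delta^{-2}$ to be small fixed multiples of $\eps$.
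\end{proof}

\section{A priori estimates along the flow}\label{sec:apriori}

\begin{thm}\label{thm:apriori}
Let $\phi_t$, $0\le t\le t_0\le1$, be a normalized smooth solution of \eqref{pot} with $\Ent(\phi_t)\le E$. Then $\omega_{\phi_{t_0}}\ge C^{-1}\omega$ and $\|\phi_{t_0}\|_{C^k(X,\omega)}\le C_k$ for all $k$. The constants depend only on $E$, $t_0$, $k$ and $(X,\omega,\T,\vv,\ww)$.
\end{thm}

The proof is divided into two lemmas. In them, gradients without a subscript refer to $\omega_\phi$.

\begin{lem}\label{lem:C0}
We have $|\phi|+|\Psi|+|F|\le C$ for $t_0/4\le t\le t_0$.
\end{lem}

\begin{proof}
Let $M(t)=1+\sup F_+$. The functions $F$ and $F^0$ differ by a bounded amount, and $F_-e^F$ is bounded. So the entropy bound controls $\int|F^0|\omega_\phi^n$. Moreover $\phi$ vanishes somewhere, and $\int\Psi\mu=\Ent(\phi)$. By \eqref{Psi} and Lemma \ref{lem:osc},
\begin{equation}\label{sublin}
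|\phi|+|\Psi|\le CM(t)^{n/(n+1)} .
\end{equation}
Choose $A\ge2$ with $\pm\Ric(\omega)\le(A-2)\omega$. For $t\ge t_1$, \eqref{heat} gives
\[
(\partial_t-\Dv)\big((t-t_1)F-A\phi\big)\le-(A-1)F+A\Psi+C .
\]
At a maximum of $(t-t_1)F-A\phi$ on $X\times[t_1,2t_1]$, either $t=t_1$ or $F\le C(1+|\Psi|)$. With \eqref{sublin} we obtain
\[
t_1M(2t_1)\le C\sup_{[t_1,2t_1]}M^{n/(n+1)}\qquad(0<2t_1\le t_0).
\]
Thus the finite number $Q=\sup_{[0,t_0]}t^{n+1}M(t)$ satisfies $Q\le CQ^{n/(n+1)}$, and $Q\le C$. This bounds $F$ from above, and bounds $|\phi|+|\Psi|$, for $t\ge t_0/8$.

Now take $t_1=t_0/8$. By \eqref{heat} and $\tr_\phi\omega\ge ce^{-F/n}$,
\[
(\partial_t-\Dv)\big((t-t_1)F+A\phi\big)\ge(A+1)F+ce^{-F/n}-C .
\]
At a minimum on $X\times[t_1,t_0]$, either $t=t_1$ or $F\ge-C$. Hence $(t-t_1)F\ge-C$.
\end{proof}

\begin{lem}\label{lem:C2}
We have $\tau:=\tr_\omega\omega_\phi\le C$ for $t_0/2\le t\le t_0$.
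\end{lem}

\begin{proof}
We work on $[t_0/4,t_0]$, where $F$ is bounded and $\tr_\phi\omega\ge c$. Write $m=m_\phi$. The Aubin--Yau inequality reads
\[
\Delta_\phi\log\tau\ge\tau^{-1}\Delta_\omega\big(F-\log\vv(m)\big)-C\tr_\phi\omega .
\]
By \eqref{Z}, $\Delta_\omega m^i=\tr_\omega{\rm Lie}_{Z_i}\omega_\phi=Z_i\tau+O(\tau)$. Also $|\nabla h|^2_\omega\le\tau|\nabla h|^2$ for any function $h$. So
\[
\tau^{-1}\Delta_\omega\log\vv(m)\le\sum_i(\log\vv)_{,i}(m)Z_i\log\tau+C(1+|\nabla m|^2).
\]
As $\partial_t\tau=\Delta_\omega(F-\Psi)$, it follows that
\[
(\partial_t-\Dv)\log\tau\le-\tau^{-1}\Delta_\omega\Psi+C\tr_\phi\omega+C_2|\nabla m|^2 .
\]
By \eqref{Z} and \eqref{Lm}, $(\partial_t-\Dv)m^i=-\langle\nabla m^i,\nabla\Psi\rangle-\Delta_\omega m_0^i$. Together with \eqref{heat}, this gives
\begin{align*}
(\partial_t-\Dv)|m|^2&\le-|\nabla m|^2+C|\nabla\Psi|^2+C,\\
(\partial_t-\Dv)F^2&\le-2|\nabla F|^2+C\tr_\phi\omega .
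\end{align*}
Put $Y=\tau e^{(C_2+1)|m|^2}$, and for $p\ge1$ let $\ell=p\log Y+F^2$. Then
\[
(\partial_t-\Dv)\ell\le-p\tau^{-1}\Delta_\omega\Psi-p|\nabla m|^2-2|\nabla F|^2+Cp\big(\tr_\phi\omega+|\nabla\Psi|^2\big).
\]
Since $\partial_t\mu=\Dv(F-\Psi)\,\mu$,
\[
\frac d{dt}\int_Xe^\ell\mu=\int_Xe^\ell\Big((\partial_t-\Dv)\ell-|\nabla\ell|^2-\langle\nabla\ell,\nabla F-\nabla\Psi\rangle\Big)\mu .
\]
We integrate the term containing $\Delta_\omega\Psi$ by parts with respect to $\omega$. Using $\mu=e^F\omega^n$ and $\log\tau=(\ell-F^2)/p-(C_2+1)|m|^2$, we get
\begin{align*}
-\int_Xe^\ell\tau^{-1}\Delta_\omega\Psi\,\mu&=\int_Xe^\ell\tau^{-1}\langle\nabla(\ell+F-\log\tau),\nabla\Psi\rangle_\omega\,\mu\\
&\le\int_Xe^\ell\big(|\nabla\ell|+C|\nabla F|+C|\nabla m|\big)|\nabla\Psi|\,\mu .
\end{align*}
By Young's inequality, all terms containing $\nabla F$ or $\nabla m$ are absorbed, and $-\frac12|\nabla\ell|^2$ is left over. With $U=e^{\ell/2}$, this yields
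\[
\frac d{dt}\int_XU^2\mu+2\int_X|\nabla U|^2\mu\le Cp^2\int_X\big(|\nabla\Psi|^2+\tr_\phi\omega\big)U^2\mu .
\]
By \eqref{Psi}, Theorem \ref{thm:holder} applies at each time to a fixed multiple of $\Psi$. Taking $\eps$ a small multiple of $p^{-2}$ in \eqref{hardy}, we obtain
\begin{equation}\label{moser}
\frac d{dt}\int_XU^2\mu+\int_X|\nabla U|^2\mu\le Cp^{2N+2}\int_XU^2\mu .
\end{equation}

By \cite{GPSS,GT}, the K\"ahler metrics in $\alpha$ with $|\log(\omega_\phi^n/\omega^n)|\le\Lambda$ satisfy a uniform Sobolev inequality
\[
\Big(\int_X|U|^{2q}\omega_\phi^n\Big)^{1/q}\le C\int_X\big(|\nabla U|^2+U^2\big)\omega_\phi^n
\]
for some $q>1$. Note that $U^2\mu$ is comparable to $Y^p\omega^n$, uniformly in $p$. Multiply \eqref{moser} by a cutoff in time and interpolate. With $\kappa'=2-1/q>1$, we get for $t_0/4\le t_1<t_2\le t_0/2$
\[
\|Y\|_{L^{p\kappa'}(X\times[t_2,t_0])}\le\Big(\frac{Cp^{2N+2}}{t_2-t_1}\Big)^{1/p}\|Y\|_{L^p(X\times[t_1,t_0])}.
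\]
Moser's iteration, started at $p=1$, bounds $\sup Y$ on $X\times[t_0/2,t_0]$ by $C\int_{t_0/4}^{t_0}\int_X\tau\,\omega^n\,dt$. The inner integral equals $n\int_X\omega^n$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:apriori}]
By Lemmas \ref{lem:C0} and \ref{lem:C2}, on $[t_0/2,t_0]$ the functions $\phi$, $\dot\phi$ and $F$ are bounded and $C^{-1}\omega\le\omega_\phi\le C\omega$. We conclude by Lemma \ref{lem:boot} below.
\end{proof}

\section{Long time existence and convergence}\label{sec:proofs}

\begin{proof}[\bf Proof of Theorem \ref{thm:exist}]
By Lemma \ref{lem:short}, there is a unique smooth solution on a maximal interval $[0,t_*)$. Suppose that $t_*<\infty$. By Lemma \ref{lem:ent} the entropy is bounded on $[0,t_*)$. Apply Theorem \ref{thm:apriori} on the intervals $[t-t_0,t]$, with $t_0=\min(1,t_*/2)$. It shows that $\phi_t$, and hence $\dot\phi_t$, stays bounded in every $C^k$ as $t\to t_*$, and that $\omega_{\phi_t}$ stays uniformly positive. So $\phi_t$ converges smoothly to a K\"ahler potential and the solution continues, a contradiction.
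\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:conv}]
The group $\G$ preserves the flow \eqref{flow} and the $1$-form $d\cM$. So $\cM(g^*\cdot)-\cM(\cdot)$ is a constant, which defines a character of $\G$. This character vanishes because $\cM$ is bounded from below.

As $\cM$ decreases along the flow, coercivity gives for each $t\ge1$ an element $g_t\in\G$ with $\cJ(g_t^*\omega_{t-1})\le C$. Apply Lemma \ref{lem:ent} and Theorem \ref{thm:apriori} to the solution $s\mapsto g_t^*\omega_{t-1+s}$, $0\le s\le1$. We find that the metrics $g_t^*\omega_t$, $t\ge1$, lie in a $C^\infty$-compact set of K\"ahler metrics. In particular $D'(t)$ is bounded, and so are all $C^k$ norms of $f_t$, measured with $\omega_t$. By \eqref{dissip}, $D$ is integrable, so $D(t)\to0$. The Poincar\'e inequality and interpolation give
\begin{equation}\label{interp}
\|f_t\|_{C^k(\omega_t)}\le C_kD(t)^{1/4}\longrightarrow0 .
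\end{equation}

We show that $D$ decays exponentially. Let $\mathcal Df=\bar\partial\nabla^{1,0}f$. The second variation formula for $\cM$, see \cite[proof of Proposition 1]{Lah}, reads
\[
-D'=\frac{d^2\cM}{dt^2}=\int_X|\mathcal Df|^2\mu-\int_X\big(\dot f-|\nabla f|^2\big)\cS\,\mu .
\]
On the other hand, differentiating the definition of $D$ and using $\Dv f=-\cS$ gives $D'=2\int\dot f\cS\,\mu+O(\|f\|_{C^2}D)$. Eliminating $\dot f$, we get
\begin{equation}\label{Dprime}
D'=-2\int_X|\mathcal Df|^2\mu+O\big(\|f\|_{C^2}D\big).
\end{equation}
Let $V$ be an invariant real holomorphic vector field, and write ${\rm Lie}_V\omega_t=dd^ch$ with $h$ invariant. Then ${\rm Lie}_V\mu=(\Dv h)\mu$, and the $\G$-invariance of $\cM$ gives
\[
0=d\cM(h)=\int_Xh\,\Dv f\,\mu=\int_Xf\,{\rm Lie}_V\mu=-\int_XV(f)\,\mu .
\]
So $\nabla^{1,0}f$ is orthogonal in $L^2(\mu)$ to the invariant holomorphic vector fields. Being invariant, it is orthogonal to all holomorphic vector fields. The operator $\bar\partial$ on vector fields has closed range, and the metrics $g_t^*\omega_t$ are uniformly equivalent. Hence $D\le C\int|\mathcal Df|^2\mu$.

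By \eqref{interp} and \eqref{Dprime}, $D'\le-cD$ for large $t$. Then \eqref{interp} shows that $\partial_t\omega_t=dd^cf_t$ decays exponentially in every $C^k(\omega_t)$. Integrating in time, first for $k=0$ and then inductively, we see that the metrics $\omega_t$ themselves are uniformly equivalent and converge exponentially fast in $C^\infty$. The limit has $f=0$, so it solves \eqref{main}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:main}]
If \eqref{main} has a solution, then $\cM$ is coercive by \cite{BDL} or \cite[Theorem 1.1]{AJL}, and Theorem \ref{thm:conv} applies. Conversely, if a solution of \eqref{flow} converges smoothly, then \eqref{dissip} shows that its limit has $D=0$, and so solves \eqref{main}.
\end{proof}

\appendix
\section{Higher regularity and short time existence}\label{app}

\begin{lem}\label{lem:boot}
Suppose that a smooth solution of \eqref{pot} on $[t_1,t_2]$ satisfies $|\phi|+|\dot\phi|\le C_0$ and $C_0^{-1}\omega\le\omega_\phi\le C_0\omega$. Then for $t_1+\delta\le t\le t_2$, each $C^k$ norm of $\phi_t$ is bounded in terms of $C_0$, $\delta$ and $k$.
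\end{lem}

\begin{proof}
The first equation of \eqref{heat} is uniformly parabolic, with bounded coefficients and right-hand side. By the Krylov--Safonov theorem, $F$ is H\"older continuous away from $t_1$. The bound on $\Delta_\omega\phi$ makes $m_\phi$ H\"older continuous in space. So at each time $\omega_\phi^n=e^F\vv(m_\phi)^{-1}\omega^n$ has a H\"older density. A solution of the complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older density is bounded in $C^{2,\beta}$ for some $\beta>0$, see \cite{Wa}.

Suppose that $\phi_t$ is bounded in $C^{k+2,\beta}$, uniformly in $t$. As $\dot\phi$ is bounded, interpolation shows that its spatial derivatives of order at most $k+2$ are also H\"older in time. The parabolic Schauder estimates for \eqref{heat} then bound $F$ in $C^{k+2,\beta'}$ for some $\beta'>0$, on a slightly shorter interval. The elliptic Schauder estimates for $\vv(m_\phi)\omega_\phi^n=e^F\omega^n$ bound $\phi_t$ in $C^{k+4,\beta'}$. We conclude by induction.
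\end{proof}

The following is due to Simanca \cite{Si} and Chen--Zheng \cite{CZ} when $\vv=1$ and $\ww$ is affine or constant.

\begin{lem}\label{lem:short}
For every smooth invariant K\"ahler potential $\phi_0$, equation \eqref{pot} has a unique smooth invariant solution starting at $\phi_0$ on some interval $[0,t_1)$.
\end{lem}

\begin{proof}
Let $h^{k,\beta}$ be the little H\"older space of invariant functions. On the open set of K\"ahler potentials in $h^{k+2,\beta}$, the map $\phi\mapsto F$ is smooth with values in $h^{k,\beta}$. Its derivative $\Dv$ generates an analytic semigroup on $h^{k,\beta}$ with domain $h^{k+2,\beta}$. By \eqref{Psi} and the Schauder estimates, $\phi\mapsto\Psi$ is smooth with values in $h^{k+2,\beta}$. Its derivative is thus a compact perturbation of $\Dv$, and the linearization of \eqref{pot} is again a generator. This holds for all $\beta\in(0,1)$, so the theory of fully nonlinear parabolic equations in continuous interpolation spaces \cite[Chapter 8]{Lu} gives a unique local solution in each $h^{k+2,\beta}$. The Schauder estimates in the proof of Lemma \ref{lem:boot} show that the higher norms remain bounded as long as the solution exists in $h^{2,\beta}$. So the solution is smooth in space, and by \eqref{pot} also in time.
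\end{proof}

\end{document}
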